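# Erdős's ternary problem in positive entropy: Lagarias's exceptional set conjectures and convergence of ×b-invariant measures under ×q

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős conjectured that only finitely many powers of 2 omit the digit 2 in base 3. We prove the corresponding statement for $2^n\lambda$ whenever the digit sequence of the real or 3-adic number $\lambda$ has positive entropy, with a bound on the number of exceptions depending only on that entropy. We also prove Lagarias's real and 3-adic exceptional set conjectures. The same method shows that if $\mu$ is an ergodic $\times b$-invariant measure of positive entropy and $q$ is multiplicatively independent of $b$, then the images of $\mu$ under $\times q^n$ converge to Lebesgue measure. Johnson and Rudolph had proved this along a sequence of density one. We determine all integer sequences with this convergence property.

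## 1. Introduction

### Previous results

Erdős [Er] conjectured that $1$, $4$ and $256$ are the only powers of 2 whose ternary expansions omit the digit 2. Dimitrov and Howe [DH] proved this for expansions with at most 25 ones. The number of nonzero ternary digits of $2^n$ tends to infinity by Senge–Straus [SS] and Stewart [St]. Narkiewicz [Na] showed that there are $O(N^{\log_3 2})$ exceptional $n\le N$, and Yu [Yu] recently obtained a power saving over this bound. Finiteness is open.

Lagarias [La] put the problem in a dynamical setting. Let $\mathcal E^{(k)}(\mathbb Z_3)$ be the set of 3-adic integers $\lambda$ such that $2^n\lambda$ omits the digit 2 for at least $k$ values of $n\geq 0$. Let $\mathcal E(\mathbb Z_3)=\bigcap_k\mathcal E^{(k)}(\mathbb Z_3)$, and define $\mathcal E(\mathbb R_+)$ in the same way. His Conjectures A and B assert that
$$\dim_H\mathcal E(\mathbb R_+)=0,\qquad \dim_H\mathcal E(\mathbb Z_3)=0 .$$
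A stronger question [ABL, §1.1] is whether the *nesting constant* $\Gamma=\lim_k\dim_H\mathcal E^{(k)}(\mathbb Z_3)$ vanishes. The best previous bound I know is due to Abram, Bolshakov and Lagarias [ABL]:
$$\dim_H\mathcal E(\mathbb Z_3)\le\Gamma\le\log_3\tfrac{1+\sqrt5}{2}=0.438\ldots$$
With arbitrary integer multipliers in place of powers of 2, the corresponding constant is positive [AL].

There is a parallel history for measures. Write $\mathbb T=\mathbb R/\mathbb Z$ and $T_nx=nx$, and let $b,q\ge2$ be multiplicatively independent integers. Furstenberg made the following conjectures, recorded in [Ly2]; see also [BG].

* **(C1)** If $F\subset\mathbb T$ is infinite, closed and $T_b$-invariant, then $T_q^nF\to\mathbb T$ in the Hausdorff metric.
* **(C3)** If $\mu$ is a non-atomic $T_b$-invariant probability measure, then $T_q^n\mu\to\mathrm{Leb}$ weakly.

For $b=3$, $q=2$ and $F=\{0\}\cup\{3^{-j}:j\ge1\}$, (C1) implies the finiteness form of Erdős's conjecture.

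Lyons [Ly1] proved (C3) for Bernoulli measures. For ergodic $\mu$ of positive entropy, Johnson and Rudolph [JR] proved convergence along a set of $n$ of Banach density one, and asked whether the exceptional $n$ can be eliminated. The pointwise theorems of Host [Hos] and Hochman–Shmerkin [HS] also involve averaging over $n$. Badea and Grivaux [BG] showed that (C3) is false without an entropy hypothesis.

### New results

Fix an integer $b\ge2$. Logarithms and entropies are in base $b$, except for $\ln$. Thus a $T_b$-invariant probability measure has entropy $h(\mu)\in[0,1]$. For a positive real number or a $b$-adic integer $\lambda$, put
$$h(\lambda)=\lim_{N\to\infty}\frac1N\log\#\{\text{words of length $N$ in the base-$b$ expansion of }\lambda\}.$$
A real number with two expansions is said to omit a word if either expansion does.

**Theorem 1.** *Let $W$ be a nonempty word of base-$b$ digits and let $\varepsilon>0$. There is $K=K(b,W,\varepsilon)$ with the following property. Let $q\ge2$ be an integer multiplicatively independent of $b$. Let $E$ be the set of $\lambda\in\mathbb Z_b$, or the set of $\lambda\in\mathbb R_+$, such that $q^n\lambda$ omits $W$ for at least $K$ values of $n\ge0$. Then $E$ has Hausdorff and packing dimension at most $\varepsilon$, and every $\lambda\in E$ satisfies $h(\lambda)\le\varepsilon$.*

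Taking $b=3$, $q=2$ and $W=2$ shows that **Conjectures A and B hold and $\Gamma=0$**. It also proves the finiteness conjecture for *every* starting value $\lambda$ with $h(\lambda)>0$. It does not prove Erdős's conjecture itself, since $h(1)=0$.

For $n\in\mathbb Z$, let $\operatorname{wt}(n)$ be the least number of terms in a representation $n=\sum\pm b^{a_i}$ with integers $a_i\ge0$, repetitions allowed.

**Theorem 2.** *For a sequence of integers $(n_k)$, the following are equivalent.*

*(a) $\operatorname{wt}(cn_k)\to\infty$ for every integer $c\ge1$.*

*(b) $T_{n_k}\mu\to\mathrm{Leb}$ for every ergodic $T_b$-invariant probability measure $\mu$ with $h(\mu)>0$.*

*In particular, if $q\geq 2$ is multiplicatively independent of $b$, then $T_q^n\mu\to\mathrm{Leb}$ for every such $\mu$.*

This answers the question of Johnson and Rudolph for ergodic measures of positive entropy.

There is also a version that is uniform in $\mu$ and $q$. Call a set $\mathcal T$ of nonzero reals *$\rho$-admissible* if it lies in a subgroup of $\mathbb R^\times$ of rank at most $\rho$, and no ratio of two distinct elements lies in $b^{\mathbb Z}$. For example, $\{q^n:n\ge0\}$ is 1-admissible.

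**Theorem 3.** *Let $f\ge0$ be continuous on $\mathbb T$, let $\rho\ge1$, and let $\varepsilon>0$. There is $K=K(b,f,\rho,\varepsilon)$ such that, for every $T_b$-invariant probability measure $\mu$ and every $\rho$-admissible set $\mathcal T$ of integers, the inequality*
$$\int f(tx)\,d\mu(x)\ \ge\ h(\mu)\int f-\varepsilon$$
*fails for fewer than $K$ elements $t\in\mathcal T$.*

The factor $h(\mu)$ is optimal, as $\mu=h\,\mathrm{Leb}+(1-h)\delta_0$ shows. If $\mu$ is also $T_q$-invariant, we recover the Rudolph–Johnson theorem [Ru, Jo] in the form $\mu\ge h(\mu)\mathrm{Leb}$. We also obtain a uniform form of (C1) for sets of positive dimension.

**Corollary 4.** *Let $F\subset\mathbb T$ be closed and $T_b$-invariant with $\dim_HF\ge\varepsilon>0$, and let $q\geq 2$ be multiplicatively independent of $b$. Then $T_q^nF$ is $\varepsilon$-dense for all but at most $K(b,\varepsilon)$ values of $n$.*

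### The method

Put $e(y)=e^{2\pi iy}$. We reveal the digits of a random point $X$ one at a time and follow the martingale of conditional expectations of $e(tX)$.

Suppose $t=t'+vb^k$ with $|v|\asymp1$, and suppose that the digits just after position $k$ carry almost no new information about $t'X \bmod 1$. If those digits are not concentrated, then the martingale is either small at time $k$ or has a definite increment there. A bounded martingale has few definite increments. So it suffices to find many such positions $k$.

Section 2 finds candidate positions by Ramsey theory. Section 3 proves the required independence by a random sampling argument, borrowed from Katz and Trevisan's work on locally decodable codes [KT]. Using positive entropy through non-atomic conditional measures is familiar from [Hos, Hoc]. The only deep input is the following theorem.

**Theorem (Evertse–Schlickewei–Schmidt [ESS, Theorem 1.1]).** *Let $\Lambda\le(\mathbb C^\times)^n$ have finite rank $R$, and let $u_1,\dots,u_n\in\mathbb C^\times$. The equation $u_1y_1+\dots+u_ny_n=1$ has at most $\exp((6n)^{3n}(R+1))$ solutions $y\in\Lambda$ in which no nonempty subsum vanishes.*

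## 2. Ladders

For $u\in\mathbb R^r$ put
$$S(u)=\{u_1b^{a_1}+\dots+u_rb^{a_r}:a_1,\dots,a_r\in\mathbb Z\}.$$

**Lemma 5.** *There is $\kappa=\kappa(r,\rho)$ such that $|\mathcal T\cap S(u)|\le\kappa$ for every $\rho$-admissible $\mathcal T$ and every $u\in\mathbb R^r$.*

*Proof.* Given $t\in\mathcal T\cap S(u)$, write $t=\sum_{l\in I}u_lb^{a_l}$ with $I\subset\{1,\dots,r\}$ minimal. Then $I\neq\emptyset$ and no nonempty subsum vanishes. The tuple $(b^{a_l}/t)_{l\in I}$ solves $\sum_{l\in I}u_ly_l=1$ and lies in a fixed group of rank at most $r(\rho+1)$. By admissibility it determines $t$. Apply [ESS] to each of the at most $2^r$ sets $I$. ∎

**Definition.** Distinct reals $t_1,\dots,t_m$ form an *$(r,m)$-ladder* if there are integers $a_{i,s}$ and reals $v_{i,s}$ ($1\le i\le m$, $1\le s\le r$), and reals $u_{s,l}$ ($1\le l<s\le r$), such that:

* **(L1)** For all $i$ and $s$,
$$t_i=\sum_{l<s}u_{s,l}\,b^{a_{i,l}}+v_{i,s}\,b^{a_{i,s}},\qquad 1\le|v_{i,s}|<b.$$
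* **(L2)** For each pair $l\ne s$, the $m$ integers $a_{i,l}-a_{i,s}$ are distinct and nonzero.

The coefficients $u_{s,l}$ do not depend on $i$, and no bound on their size is required. A sublist of a ladder is again a ladder.

**Lemma 6.** *If an infinite set $\mathcal T\subset\mathbb R$ meets every $S(u)$ in a finite set, then it contains an $(r,m)$-ladder for all $r$ and $m$.*

*Proof.* Take a sequence of distinct elements $t_i\in\mathcal T$. Suppose $u_l$ and $a_{i,l}$ have been chosen for $l<s$. By hypothesis, the remainder $t_i-\sum_{l<s}u_lb^{a_{i,l}}$ is nonzero for all large $i$. Write it as $v_{i,s}b^{a_{i,s}}$ with $1\le|v_{i,s}|<b$, and pass to a subsequence on which $v_{i,s}$ converges to a limit $u_s$.

The next remainder is then $o(b^{a_{i,s}})$. After $r$ steps, we therefore have $a_{i,l}-a_{i,s}\to\infty$ whenever $l<s$. Put $u_{s,l}=u_l$ and choose $m$ sufficiently large and widely spaced indices. ∎

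For the uniform results we need a finite version of Lemma 6. The next lemma is a form of Pór's universality theorem for vector sequences [Po]. We include a proof.

**Lemma 7.** *Fix $d\ge2$, $m\ge1$ and $Q>1$. Every sufficiently long sequence in $\mathbb R^d$, any $d$ terms of which are linearly independent, has a subsequence $w_1,\dots,w_m$ with the following property. There are linear forms $\phi_1,\dots,\phi_d$, nonzero at every $w_i$, such that*
$$\left|\frac{\phi_{k+1}(w_{i'})}{\phi_k(w_{i'})}\right|>Q\left|\frac{\phi_{k+1}(w_i)}{\phi_k(w_i)}\right|\qquad(i<i',\ 1\le k<d).\tag{1}$$
*The required length depends only on $d,m,Q$.*

*Proof.* In a plane, write $[z,z']=|\det(z,z')|$. We first claim that every sufficiently long sequence of pairwise independent vectors in a plane contains terms $z_1,z_2,z_3,z_4$, in this order, with
$$[z_1,z_3][z_2,z_4]>Q\,[z_1,z_2][z_3,z_4].\tag{2}$$

The inequality is unaffected by changing basis or rescaling the vectors. After passing to a monotone subsequence, we may therefore assume the vectors are $(1,y_i)$ with $y_1<\dots<y_n$. Both $[z_1,z_3]/[z_1,z_2]$ and $[z_2,z_4]/[z_3,z_4]$ then exceed 1. If (2) always fails, both are always at most $Q$.

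For $3\le i\le n-3$, the index quadruples $(i,i+1,n-1,n)$ and $(1,2,i,i+1)$ now give
$$2Q(y_{i+1}-y_i)\ge(y_{n-1}-y_i)+(y_{i+1}-y_2)\ge y_{n-1}-y_2.$$
Summing over $i$ gives $n\le2Q+5$. This proves the claim.

Now work in $\mathbb R^d$. For $1\le k<d$, write a subsequence of length $d+2$ as $(A,z_1,z_2,z_3,z_4,B)$, where $A$ has $k-1$ terms and $B$ has $d-k-1$ terms. Call it *$k$-good* if (2) holds in the plane $\mathbb R^d/\operatorname{span}(A,B)$. Colour it by the set of $k$ for which it is $k$-good.

Ramsey's theorem gives a long monochromatic subsequence. Apply the claim with $A$ its first $k-1$ terms and $B$ its last $d-k-1$ terms. This shows that its colour contains every $k$.

Choose terms $p_1,\dots,p_{d-1},w_1,\dots,w_m,p'_2,\dots,p'_d$ of this subsequence, in order, and set
$$\phi_k(w)=\det(p_1,\dots,p_{k-1},w,p'_{k+1},\dots,p'_d).$$
Then (1) says exactly that $(p_1,\dots,p_k,w_i,w_{i'},p'_{k+1},\dots,p'_d)$ is $k$-good. ∎

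**Lemma 8.** *Given $r,m,\kappa$, there is $K=K(b,r,m,\kappa)$ with the following property. If $\mathcal T$ is a set of at least $K$ nonzero reals and $|\mathcal T\cap S(u)|\le\kappa$ for all $u\in\mathbb R^r$, then $\mathcal T$ contains an $(r,m)$-ladder.*

*Proof.* We show by induction on $s\le r$ that, for every $m$, any sufficiently large such set contains an $(s,m)$-ladder. The case $s=1$ is immediate. For $s<r$, start with an $(s,M)$-ladder with $M$ large. Put $d=s+1$ and
$$w_i=(t_i,b^{a_{i,1}},\dots,b^{a_{i,s}})\in\mathbb R^d.$$

*General position.* Consider a hyperplane $c_0t+\sum_l c_lz_l=0$. If $c_0\ne0$, it contains at most $\kappa$ of the $w_i$, by hypothesis. If $c_0=0$ and it contains $w_i$, then the two largest of the numbers $|c_l|b^{a_{i,l}}$ have ratio in $[1,s]$. For each ordered pair $(l,l')$, this allows at most $s$ values of $a_{i,l}-a_{i,l'}$. By (L2), the hyperplane contains at most $s^3$ of the $w_i$.

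Thus every proper subspace contains at most $\kappa+s^3$ of the $w_i$. Choose vectors successively, avoiding the span of every set of at most $d-1$ earlier choices. For large $M$, this gives as long a sequence as we wish in which any $d$ terms are independent.

*A new position.* Apply Lemma 7 with $Q=b^2$ to obtain a long subsequence and forms $\phi_k$. Its conclusions are finitely many open conditions on the forms, and are unaffected by rescaling them. We may therefore assume that the coefficient of $t$ in each $\phi_k$ is 1.

Put $g_{i,k}=\lfloor\log|\phi_k(w_i)|\rfloor$. For $i<i'$, inequality (1) shows that the $s+1$ integers $g_{i',k}-g_{i,k}$ are strictly increasing in $k$. Hence for some $k$,
$$g_{i',k}-g_{i,k}\notin\{a_{i',l}-a_{i,l}:1\le l\le s\}.\tag{3}$$
Colour the pair $\{i,i'\}$ by such a $k$. By Ramsey's theorem there are $m+s$ indices all of whose pairs have the same colour $k$.

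For these indices set $a_{i,s+1}=g_{i,k}$, and define $u_{s+1,l}$ by $\phi_k(t,z)=t-\sum_lu_{s+1,l}z_l$. Then (L1) holds at level $s+1$. By (3), for each $l\le s$ the integers $a_{i,l}-a_{i,s+1}$ are distinct. Discarding at most $s$ indices makes them all nonzero. ∎

## 3. Equidistribution along ladders

Let $X$ be any random variable in $[0,1)$, with base-$b$ digits $x_1,x_2,\dots$. No invariance is assumed. Let $\mathcal F_k$ be the σ-algebra generated by $x_1,\dots,x_k$. Write
$$X_k=\{b^kX\},\qquad x_{(k,k+\ell]}=(x_{k+1},\dots,x_{k+\ell}),\qquad H_N=H(x_1,\dots,x_N).$$
Here $H$ is Shannon entropy, and $I$ will denote mutual information.

**Lemma 9 (sampling).** *Let $(V_\omega)_{\omega\in\Omega}$ be a finite family of random variables, each taking at most $D$ values, and write $V_B=(V_\omega)_{\omega\in B}$. For each $k$ in a finite set $J\subset\mathbb Z_{\ge0}$, let $B_{k,1},\dots,B_{k,m}\subset\Omega$ be pairwise disjoint sets of equal size at most $r$. Then*
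$$\sum_{k\in J}\frac1m\sum_{i=1}^m I\big(x_{(k,k+\ell]};V_{B_{k,i}}\mid\mathcal F_k\big)\le2\ell\,m^{-1/r}|\Omega|\log D.$$

*Proof.* For any fixed $\Sigma\subset\Omega$, the chain rule gives
$$\sum_{k\in J}I(x_{(k,k+\ell]};V_\Sigma\mid\mathcal F_k)\le\ell\sum_{k\ge0}I(x_{k+1};V_\Sigma\mid\mathcal F_k)\le\ell H(V_\Sigma)\le\ell|\Sigma|\log D.\tag{4}$$

Now choose $\Sigma$ by including each element independently with probability $m^{-1/r}$. Fix $k$. The events $B_{k,i}\subset\Sigma$ are independent and have the same probability, which is at least $1/m$. So at least one occurs with probability at least $1/2$.

When this happens, select one such $i$ uniformly. By symmetry, each $i$ is selected with probability at least $1/(2m)$. For the selected $i$, the $k$-th term on the left of (4) is at least $I(x_{(k,k+\ell]};V_{B_{k,i}}\mid\mathcal F_k)$. Averaging (4) over $\Sigma$ proves the lemma. ∎

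Fix an integer $L\ge1$. For a probability measure $\nu$ on $[0,1]$, put
$$\sigma(\nu)=\min_{\xi\in\mathbb R,\ 1\le|\xi|\le Lb}\Big(1-\Big|\int e(\xi y)\,d\nu(y)\Big|^2\Big)^{1/2}.$$
Let $\sigma_k$ be the value of $\sigma$ at the conditional law of $X_k$ given $\mathcal F_k$. It is an $\mathcal F_k$-measurable random variable with values in $[0,1]$.

**Proposition 10.** *Let $f\ge0$ be a trigonometric polynomial of degree at most $L$, and let $\theta,\varepsilon>0$. There are $r,m$, depending only on $b,f,L,\theta,\varepsilon$, with the following property. For every $(r,m)$-ladder $t_1,\dots,t_m$ there is $N_0$ such that, for all $N\ge N_0$ and all $X$,*
$$\frac1{mN}\sum_{i=1}^m\sum_{j=0}^{N-1}\mathbb E f(t_ib^jX)\ \ge\ \Big(\frac1N\sum_{k=0}^{N-1}\mathbb P(\sigma_k\ge\theta)\Big)\int f-\varepsilon.$$

*Proof.* Choose $\eta>0$ with $9\eta\theta^{-1}\sum_n|\hat f(n)|\le\varepsilon/2$. Then choose positive integers $\ell,r,D,m$, in this order, so that
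$$2\pi Lb^{1-\ell}\le\eta,\qquad \ell/r\le\eta^2,\qquad 2\pi Lr/D\le\eta,\qquad 8\ell r\,m^{-1/r}\ln D\le\eta^2.\tag{5}$$

Given a ladder, let $a_*=\max|a_{i,s}|$ and assume $N>7a_*$. Let $\operatorname{Avg}$ denote the average over triples $(i,j,s)$ with
$$1\le i\le m,\qquad a_*\le j<N,\qquad 1\le s\le r.$$
For such a triple, always write $k=j+a_{i,s}$. Thus $0\le k<N+a_*$.

Fix an integer $n$ with $1\le|n|\le L$, and put
$$Y=e(nt_ib^jX),\qquad M_p=\mathbb E[Y\mid\mathcal F_p].$$
We will show that
$$\operatorname{Avg}\|\sigma_kM_k\|_2\le9\eta.\tag{6}$$

*Step 1: the martingale increments are small on average.* For fixed $i,j$, the martingale $(M_p)$ does not depend on $s$. The $r$ values of $k$ are distinct by (L2). Orthogonality of martingale increments gives
$$\sum_{s=1}^r\|M_{k+\ell}-M_k\|_2^2\le\ell\sum_{p\ge0}\|M_{p+1}-M_p\|_2^2\le\ell.$$
By Cauchy–Schwarz and (5),
$$\operatorname{Avg}\|M_{k+\ell}-M_k\|_2\le\eta.\tag{7}$$

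*Step 2: factorization.* Put $\xi=nv_{i,s}$, so that $1\le|\xi|\le Lb$. By (L1), $Y=G\Phi Z$, where
$$G=\prod_{l<s}e(nu_{s,l}b^{j+a_{i,l}}X),\qquad \Phi=e(\xi\lfloor b^kX\rfloor),\qquad Z=e(\xi X_k).$$
The factor $\Phi$ is $\mathcal F_k$-measurable. Define
$$V^{s}_{l,p}=\lfloor D\{u_{s,l}b^pX\}\rfloor,\qquad G'=\prod_{l<s}e\big(nV^s_{l,\,j+a_{i,l}}/D\big),\qquad Z'=e(\xi b^{-\ell}\lfloor b^\ell X_k\rfloor).$$
By (5), $|G-G'|\le\eta$ and $|Z-Z'|\le\eta$. The variable $Z'$ is $\mathcal F_{k+\ell}$-measurable.

*Step 3: the next $\ell$ digits say little about $G'$.* Put
$$\Delta=\big\|\mathbb E[G'\mid\mathcal F_{k+\ell}]-\mathbb E[G'\mid\mathcal F_k]\big\|_2.$$
Fix $s$. Apply Lemma 9 to the variables $V^s_{l,p}$, with $J=\{0,\dots,N+a_*-1\}$ and
$$\Omega=\{(l,p):1\le l<s,\ -2a_*\le p<N+3a_*\},$$
$$B_{k,i}=\{(l,\ k+a_{i,l}-a_{i,s}):1\le l<s\}.$$
For each fixed $k\in J$, these $m$ sets are disjoint by (L2).

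When $k=j+a_{i,s}$, the variable $G'$ is a function of $V^s_{B_{k,i}}$ of modulus 1. Pinsker's inequality, applied on each atom of $\mathcal F_{k+\ell}$, gives
$$\Delta^2\le2(\ln b)\,I\big(x_{(k,k+\ell]};V^s_{B_{k,i}}\mid\mathcal F_k\big).$$
For each $i$, the map $j\mapsto k$ is injective. Lemma 9 and (5) therefore yield
$$\operatorname{Avg}\Delta^2\le4\ell\,m^{-1/r}\,\frac{r(N+5a_*)}{N-a_*}\ln D\le\eta^2.\tag{8}$$

*Step 4: proof of (6).* Let $\gamma=\Phi\,\mathbb E[G'\mid\mathcal F_k]$. It is $\mathcal F_k$-measurable and $|\gamma|\le1$. By Step 2, $M_{k+\ell}$ is within $2\eta$ of $\Phi Z'\,\mathbb E[G'\mid\mathcal F_{k+\ell}]$. Hence
$$\|M_{k+\ell}-\gamma Z\|_2\le\tau:=\Delta+3\eta.$$
Put $\zeta=\mathbb E[Z\mid\mathcal F_k]$. Projecting onto $L^2(\mathcal F_k)$ and onto its orthogonal complement gives
$$\|M_k-\gamma\zeta\|_2\le\tau,\qquad\|(M_{k+\ell}-M_k)-\gamma(Z-\zeta)\|_2\le\tau.$$
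Moreover, $\mathbb E[|Z-\zeta|^2\mid\mathcal F_k]=1-|\zeta|^2\ge\sigma_k^2$. Therefore
$$\|\sigma_kM_k\|_2\le\|\sigma_k\gamma\|_2+\tau\le\|\gamma(Z-\zeta)\|_2+\tau\le\|M_{k+\ell}-M_k\|_2+2\tau.$$
Together with (7) and (8), this proves (6).

*Step 5: conclusion.* The event $A_k=\{\sigma_k\ge\theta\}$ lies in $\mathcal F_k$ and does not depend on $n$. We have
$$|\mathbb E[1_{A_k}Y]|=|\mathbb E[1_{A_k}M_k]|\le\theta^{-1}\|\sigma_kM_k\|_2.$$
Use $f\ge0$, expand $f$ in its Fourier series, and apply (6) to each nonzero frequency:
$$\operatorname{Avg}\mathbb Ef(t_ib^jX)\ge\operatorname{Avg}\mathbb E[1_{A_k}f(t_ib^jX)]\ge\big(\operatorname{Avg}\mathbb P(A_k)\big)\int f-\frac\varepsilon2.$$
Replacing the first and last averages by those in the statement introduces an error $O(\|f\|_\infty a_*/N)$, uniformly in $X$. This is at most $\varepsilon/2$ for large $N$. ∎

## 4. Entropy and non-concentration

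It remains to bound $\mathbb P(\sigma_k\ge\theta)$ from below. We give one bound that is uniform in $X$, and a stronger one for a fixed ergodic measure.

**Lemma 11.** *Given $L$ and $\varepsilon>0$, there are $\theta>0$ and $N_1$ such that, for all $N\ge N_1$ and all $X$,*
$$\frac1N\sum_{k=0}^{N-1}\mathbb P(\sigma_k\ge\theta)\ge\frac{H_N}N-\varepsilon.$$

*Proof.* Put $C=2+\log(4Lb+2)$. Choose an integer $\ell\ge2C/\varepsilon$ and let $\theta=b^{-2\ell}$.

Condition on an atom of $\mathcal F_k$ on which $\sigma_k<\theta$. For some $\xi$ with $1\le|\xi|\le Lb$, the variable $e(\xi X_k)$ has conditional variance less than $\theta^2$. Let $\zeta$ be its conditional mean. By Chebyshev's inequality, with conditional probability at least $1-\theta$, the point $X_k$ lies in
$$R=\{y\in[0,1):|e(\xi y)-\zeta|\le b^{-\ell}\}.$$

Write $\|z\|$ for the distance from $z$ to $\mathbb Z$, so that $|e(z)-1|\ge4\|z\|$. Any $y,y'\in R$ satisfy $\|\xi(y-y')\|\le b^{-\ell}/2$. Thus $R$ is covered by $2Lb+1$ intervals of length $b^{-\ell}$, and its points have at most $4Lb+2$ initial words of length $\ell$.

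On this atom, the entropy of $x_{(k,k+\ell]}$ is therefore at most $\log2+\log(4Lb+2)+\theta\ell\le C$. On every atom it is at most $\ell$. Hence
$$H_{k+\ell}-H_k\le\ell\,\mathbb P(\sigma_k\ge\theta)+C.$$
The sum of the left side over $0\le k<N$ is $\sum_{p=0}^{\ell-1}(H_{N+p}-H_p)\ge\ell(H_N-\ell)$. Divide by $\ell N$ and take $N_1\ge2\ell/\varepsilon$. ∎

**Lemma 12.** *Suppose the law $\mu$ of $X$ is $T_b$-invariant and ergodic, with $h(\mu)>0$. Given $L$ and $\varepsilon>0$, there is $\theta>0$ such that $\liminf_k\mathbb P(\sigma_k\ge\theta)\ge1-\varepsilon$.*

*Proof.* Extend the digits to a stationary ergodic process $(x_j)_{j\in\mathbb Z}$. Let $\nu_k$ be the conditional law of $X=\sum_{j\geq 1}x_jb^{-j}$ given $x_{-k+1},\dots,x_0$. Let $\nu$ be its conditional law given $(x_j)_{j\le0}$.

By stationarity, $\sigma_k$ has the same law as $\sigma(\nu_k)$. By martingale convergence, $\nu_k\to\nu$ weakly on $[0,1]$ almost surely. Characteristic functions then converge uniformly on compact sets, so $\sigma(\nu_k)\to\sigma(\nu)$ almost surely.

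The ergodic theorem, applied to the conditional information function, gives
$$-\frac1N\log\mathbb P\big(x_1,\dots,x_N\mid(x_j)_{j\le0}\big)\to h(\mu)>0\quad\text{almost surely}.$$
Hence $\nu(\{X\})=0$ almost surely. The conditional expectation of $\nu(\{X\})$ given $(x_j)_{j\le0}$ is $\sum_y\nu(\{y\})^2$, so $\nu$ is almost surely non-atomic.

The characteristic function of a non-atomic probability measure has modulus less than 1 at every $\xi\ne0$. By compactness, $\sigma(\nu)>0$ almost surely. Choose $\theta>0$ with $\mathbb P(\sigma(\nu)>\theta)\ge1-\varepsilon$ and apply Fatou's lemma. ∎

## 5. Proofs of the main theorems

Theorems 1 and 3 follow from a statement about arbitrary measures and real multipliers.

**Theorem 13.** *Let $f\ge0$ be continuous on $\mathbb T$, let $\rho\ge1$, and let $\varepsilon>0$. There is $K=K(b,f,\rho,\varepsilon)$ with the following property. For every $\rho$-admissible set $\mathcal T$ of size $K$ there is $N_0$ such that, for every $N\ge N_0$ and every random variable $X\in[0,1)$, some $t\in\mathcal T$ satisfies*
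$$\frac1N\sum_{j=0}^{N-1}\mathbb Ef(tb^jX)\ge\frac{H_N}{N}\int f-\varepsilon.$$

*Proof.* By Fejér's theorem, we may assume that $f$ is a nonnegative trigonometric polynomial, of degree at most $L$ say. Take $\theta$ from Lemma 11 with error $\varepsilon/(2+2\int f)$. Take $r,m$ from Proposition 10 with error $\varepsilon/2$.

By Lemmas 5 and 8, there is $K$ such that every $\rho$-admissible set of size $K$ contains an $(r,m)$-ladder. For large $N$, Proposition 10 and Lemma 11 give the inequality on average over this ladder, and hence for one of its elements. ∎

**Proof of Theorem 3.** Let $X$ have law $\mu$. For an integer $t$, invariance gives $\mathbb Ef(tb^jX)=\int f(tx)\,d\mu(x)$. Also $H_N/N\ge h(\mu)$. By Theorem 13, every $K$-element subset of $\mathcal T$ contains an element satisfying the required inequality. ∎

**Proof of Corollary 4.** The topological entropy of $F$, in base $b$, equals $\dim_HF$ [Fu]. By the variational principle, $F$ carries an invariant measure $\mu$ with $h(\mu)\ge\varepsilon/2$.

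Cover $\mathbb T$ by finitely many open arcs of length at most $\varepsilon$. For each arc, apply Theorem 3 to $\{q^n\}$, with error $\varepsilon/4$ and a function $f\ge0$ of integral 1 supported in the arc. Apart from boundedly many $n$, the set $T_q^nF$ meets every arc. ∎

**Proof of Theorem 1.** Let $U\subset(0,1)$ be the interior of the interval of numbers whose expansion begins with $W$. Choose a continuous $f\ge0$ supported in $U$ with $\int f=1$. Take $K$ from Theorem 13 with $\rho=1$. Fix $n_1<\dots<n_K$, and let
$$C_N=\{x\in[0,1):\{q^{n_i}b^jx\}\notin U\text{ for }1\le i\le K,\ 0\le j<N\}.$$

For each word of length $N$ that begins a point of $C_N$, choose one such point. Let $X$ be uniform on the chosen points. Every expectation in Theorem 13 vanishes, so $H_N\le\varepsilon N$ for large $N$. Thus, for large $N$,
$$\text{the points of $C_N$ have at most $b^{\varepsilon N}$ initial words of length $N$.}\tag{9}$$

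Let $\mathcal C$ be the set of $\lambda$ for which all of $q^{n_1}\lambda,\dots,q^{n_K}\lambda$ omit $W$.

*Real case.* If $\lambda\in\mathcal C$, then $\{b^k\lambda\}\in C_N$ for every $k\ge0$, because the $q^{n_i}$ are integers. By (9), at most $b^{\varepsilon N}$ words of length $N$ occur after the point in elements of $\mathcal C$.

*The $b$-adic case.* Write $\lambda=\cdots\lambda_2\lambda_1\lambda_0\in\mathcal C$, and put $y_k=(\lambda\bmod b^k)/b^k$. For $0\le j\le k-|W|$,
$$\{q^{n_i}b^jy_k\}=\frac{q^{n_i}\lambda\bmod b^{k-j}}{b^{k-j}}\notin U.$$
So $y_k\in C_N$ whenever $k\ge N+|W|$. Its initial word of length $N$ is $\lambda_{k-1}\cdots\lambda_{k-N}$. Any word of length $N$ in $\lambda$ is determined by its lowest $|W|$ digits and by the word of length $N$ located $|W|$ places higher. By (9), at most $b^{|W|+\varepsilon N}$ words of length $N$ occur in elements of $\mathcal C$.

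In both cases $h(\lambda)\le\varepsilon$ for every $\lambda\in\mathcal C$. The same counts show that $\mathcal C$ has upper box dimension at most $\varepsilon$, in the real case after intersecting with any interval $[p,p+1)$, $p\in\mathbb Z$. Finally, $E$ is the countable union of the sets $\mathcal C$ over all choices of $n_1<\dots<n_K$. Hausdorff and packing dimension are countably stable, which completes the proof. ∎

**Proof of Theorem 2.** *(a) implies (b).* We first show that for each $u\in\mathbb R^r$ there is an integer $c\ge1$ such that $\operatorname{wt}(cn)$ is bounded on $S(u)\cap\mathbb Z$.

Choose a $\mathbb Q$-linear map $\psi:\mathbb R\to\mathbb Q$ with $\psi(1)=1$, and choose $c$ so that every $c_l=c\,\psi(u_l)$ is an integer. If $n=\sum u_lb^{a_l}$ is an integer, then applying $\psi$ gives $cn=\sum c_lb^{a_l}$. The terms with $a_l<0$ add up to an integer of absolute value at most $\sum|c_l|$. Thus $\operatorname{wt}(cn)\le2\sum|c_l|$.

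By (a), each $S(u)$ therefore contains $n_k$ for only finitely many $k$. By Lemma 6, every subsequence of $(n_k)$ contains $(r,m)$-ladders for all $r,m$.

Let $X$ have law $\mu$, let $f\ge0$ be a trigonometric polynomial, and let $\varepsilon>0$. Apply Proposition 10 with the $\theta$ of Lemma 12, use invariance, and let $N\to\infty$. We find that every subsequence of $(n_k)$ has a term $t$ with
$$\int f(tx)\,d\mu(x)\ge(1-\varepsilon)\int f-\varepsilon.$$
Hence $\liminf_k\int f(n_kx)\,d\mu\ge\int f$. Every weak limit point of $(T_{n_k}\mu)$ is thus a probability measure dominating $\mathrm{Leb}$, and so equals $\mathrm{Leb}$.

*(b) implies (a).* Let $\mu$ have independent digits, equal to 0 with probability $3/4$ and to 1 with probability $1/4$. It is ergodic and has positive entropy. We have
$$\big|\tfrac34+\tfrac14e(y)\big|\ge\max\big(\tfrac12,\,1-\tfrac\pi2\|y\|\big)\ge \exp(-\pi\|y\|).$$
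The function $n\mapsto\sum_{j\ge1}\|n/b^j\|$ is subadditive, and is at most 1 at $n=\pm b^a$. Hence
$$|\hat\mu(n)|=\prod_{j\ge1}\big|\tfrac34+\tfrac14e(n/b^j)\big|\ge\exp(-\pi\operatorname{wt}(n)).$$
By (b), $\hat\mu(cn_k)\to0$ for every $c\ge1$, and (a) follows.

*The sequence $q^n$ satisfies (a).* If $\operatorname{wt}(cq^n)\le R$, then $q^n\in S(u)$ for some $u\in\{0,\pm1/c\}^R$. By Lemma 5, this happens for only finitely many $n$. ∎
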